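\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fh}{\mathfrak{h}}
\let\phi\varphi

\begin{document}

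\title{Orbit equivalence superrigidity of Poisson point processes on Property (T) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Poisson action of a locally compact group with Property (T) is orbit equivalence superrigid with respect to all Lie groups, connected or not. This extends Popa's theorem from countable targets to Lie targets. For a Property (T) Lie group without compact normal subgroups, it follows that the Palm equivalence relation of the Poisson process determines the group together with the intensity measure. The fundamental group of this relation consists of the factors by which automorphisms of the group scale Haar measure, which answers a question of Mellick for these groups. The fundamental groups that occur are exactly $\RR_+$ and its countable subgroups. We also show that the Poisson action of $\mathrm{PSp}(n,1)$, $n\ge2$, is W$^*$-superrigid among unimodular locally compact groups.
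\end{abstract}

\section*{Introduction}

Let $G$ be a unimodular, locally compact and second countable (lcsc) group. Moving the root among the points of a free invariant point process on $G$ defines a probability measure preserving (pmp) countable equivalence relation, the \emph{Palm equivalence relation}. It forgets the positions of the points, but it decides which abstract graphs can be built on them as factors. We write $\Rel(G,\lambda)$ for the Palm equivalence relation of the Poisson process whose intensity measure is the Haar measure $\lambda$.

How much of $G$ does this relation remember? For noncompact amenable groups it is always the ergodic hyperfinite relation. If $G$ is nondiscrete, has Property (T) and has no nontrivial compact normal subgroup, Mellick \cite{Mel} showed that no restriction or amplification of $\Rel(G,\lambda)$ is freely generated by a countable group. He then asked for its \emph{fundamental group}. This is the subgroup of $\RR_+$ generated by those $t\le1$ for which the restriction to a set of measure $t$ is isomorphic to the whole relation.

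Mellick's theorem concerns cocycles into countable groups, which are controlled by Popa's cocycle superrigidity theorem \cite{Popa,F07}. His question concerns cocycles into $G$ itself. Popa's argument needs a bi-invariant metric on the target, and groups such as $\mathrm{Sp}(n,1)$ or $\RR^3\rtimes \mathrm{SL}_3(\ZZ)$ have none. We remove this restriction for orbit equivalence cocycles into Lie groups. Throughout, a \emph{Lie group} is a real Lie group with at most countably many components, so countable groups are included.

\begin{thm}\label{main}
Let $G$ be a noncompact lcsc group with Property (T), and let $G\curvearrowright X$ be a free, mixing and malleable pmp action, such as the Poisson action if $G$ is nondiscrete. Let $H$ be a unimodular Lie group with no nontrivial normal torus. Suppose that a free ergodic pmp action $H\curvearrowright Y$ is stably orbit equivalent to $G\curvearrowright X$.

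Then there is a continuous homomorphism $\rho:G\to H$, with compact kernel and closed image of finite covolume, such that $H\curvearrowright Y$ is induced from $\rho(G)\curvearrowright X/\ker\rho$.
\end{thm}

The condition on tori is a normalisation: dividing $H$ and $Y$ by the largest normal torus does not change the stable orbit equivalence class. When both actions are Poisson we obtain a classification.

\begin{thm}\label{classification}
Let $G$ and $H$ be nondiscrete lcsc groups with Property (T) and no nontrivial compact normal subgroups, at least one of which is a Lie group. Then $\Rel(G,\lambda_G)\cong\Rel(H,\lambda_H)$ if and only if some isomorphism of topological groups $G\to H$ carries $\lambda_G$ to $\lambda_H$.
\end{thm}

Let $\Mod(G)$ be the group of those $t>0$ such that $\alpha_*\lambda=t\lambda$ for some $\alpha\in\Aut(G)$.

\begin{thm}\label{fundamental}
Let $G$ be a nondiscrete Lie group with Property (T) and no nontrivial compact normal subgroup. Then the fundamental group of $\Rel(G,\lambda)$ is $\Mod(G)$. The groups that arise in this way are exactly $\RR_+$ and its countable subgroups.
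\end{thm}

For instance, the fundamental group is trivial for connected semisimple $G$, and it is $\RR_+$ for $\RR^3\rtimes\mathrm{SL}_3(\RR)$. Mellick asked his question for arbitrary lcsc groups. We do not settle it for nondiscrete totally disconnected groups; see Question \ref{tdlc}.

In rank one, uniqueness of Cartan subalgebras \cite{BDV} lets us pass to von Neumann algebras.

\begin{thm}\label{wstar}
Let $G$ be $\mathrm{PSp}(n,1)$ with $n\ge2$, or $F_4^{-20}$, and let $G\curvearrowright X$ be its Poisson action. Let $H$ be any unimodular lcsc group with no nontrivial compact normal subgroup, and $H\curvearrowright Y$ a free pmp action. If $L^\infty(X)\rtimes G\cong L^\infty(Y)\rtimes H$, then $G\cong H$ and the two actions are conjugate.
\end{thm}

For countable $H$, Theorem \ref{main} is due to Popa \cite{Popa}; see \cite{F07,PV} for nondiscrete $G$. For $H$ simple of higher rank it follows from the work of Zimmer \cite{Z84} and Furman \cite{F99}; see \cite{BFS} for the locally compact setting. Zimmer \cite{Z81} also recovered higher rank semisimple quotients of connected Lie groups from their orbit relations. Brothier, Deprez and Vaes \cite{BDV} proved W$^*$ strong rigidity for irreducible actions of product groups, with hypotheses on both actions. Property (T) relations with fundamental group $\RR_+$ were constructed by Popa and Vaes \cite{PV}.

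The strategy is to untwist the orbit equivalence cocycle one layer at a time along a normal series of $H$. Popa's argument handles the layers that carry an invariant metric, and the superrigidity theorems for simple Lie groups handle the semisimple quotient. The main difficulty is the nilradical. An arbitrary Property (T) group may act on its layers, so no semisimple theory is available, and the action need not be isometric, so Property (T) does not apply directly. We show that Property (T) still forces a logarithmic moment on cocycles with values in any finite dimensional representation (Proposition \ref{moment}). This suffices for a Mautner argument along one line in the nilradical. Mixing then spreads the conclusion to the whole group.

\subsection*{Structure of paper}

Section \ref{basics} contains the definitions and the normal series. Section \ref{linear} treats the nilradical, and Section \ref{semisimple} the semisimple quotient. We prove Theorem \ref{main} in Section \ref{superrigidity}, and the other three theorems in Section \ref{applications}.

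\tableofcontents

\section{Cross-sections and couplings}\label{basics}

\subsection{Basic definitions}

All measure spaces are standard, and ``free'' means essentially free. A \emph{cocycle} is a measurable map $c:G\times X\to H$ with $c(gg',x)=c(g,g'x)c(g',x)$. Unless we say otherwise, such identities hold almost everywhere for each choice of group elements. We \emph{gauge} $c$ by $\phi:X\to H$ when we replace it with the cohomologous cocycle $\phi(gx)c(g,x)\phi(x)^{-1}$. A map $f$ from $X$ to an $H$-space is \emph{$c$-equivariant} if $f(gx)=c(g,x)f(x)$.

We use the following facts about a group with Property (T), see \cite{BHV}. It is compactly generated, it has no nonzero continuous homomorphism to $\RR$, and its continuous affine isometric actions on Hilbert spaces have fixed points. Call a symmetric probability measure $m$ on the group \emph{admissible} if it has a continuous compactly supported density which is positive on a compact generating neighbourhood of $1$. For such $m$ there is a constant $C$ such that, in every unitary representation,
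\begin{equation}\label{gap}
\operatorname{dist}(\xi,\text{invariant vectors})^2\le C\int\|g\xi-\xi\|^2\,dm(g).
\end{equation}

\begin{defn}
Let $G\curvearrowright X$ be a free ergodic pmp action of a unimodular lcsc group. A \emph{cross-section} is a Borel set $X_0\subset X$ such that $\{g\in G\mid g^{-1}x\in X_0\}$, for random $x$, is a nonempty point process of finite intensity. The \emph{intensity measure} of $X_0$ is that of this process; it is a Haar measure. The orbit relation restricts to a countable equivalence relation on $X_0$ which preserves the Palm probability measure. Two actions are \emph{stably orbit equivalent} if they have cross-sections with isomorphic relations.
\end{defn}

See \cite{Mel,KPV} for details. The configurations containing the identity form a cross-section of the Poisson action, and its relation is $\Rel(G,\lambda)$. Passing to a subset of Palm measure $t$ multiplies the intensity measure by $t$. Two cross-sections of one action with the same intensity measure have isomorphic relations, because they are sets of equal measure for the ergodic relation on their union.

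\begin{defn}[Popa]
An action $G\curvearrowright X$ is \emph{malleable} if the identity is joined to the flip by a weakly continuous path $(\alpha_t)_{0\le t\le1}$ of measure preserving automorphisms of $X\times X$ that commute with $G$.
\end{defn}

\begin{example}
The Poisson action of a nondiscrete noncompact unimodular group is free and mixing \cite{Mel}. It is also malleable, by a variant of Mellick's argument for the marked process. View $X\times X$ as a Poisson process $\Pi$ of double intensity with independent fair signs on its points. Choose a Borel function $p$ on rooted configurations which is uniform on $[0,1]$ under the Palm measure of $\Pi$. Let $\alpha_t$ reverse the sign at $g\in\Pi$ exactly when $p(g^{-1}\Pi)\le t$.
\end{example}

\subsection{Couplings}

A \emph{coupling} of unimodular groups $G$ and $H$ is a measure preserving $G\times H$-space $\Omega$ with two systems of coordinates
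\[
(X,\mu)\times(H,\lambda_H)\;\cong\;\Omega\;\cong\;(G,\lambda_G)\times(Y,\nu),
\]
where $\mu$ and $\nu$ are finite, in which the action reads
\[
(g,h)(x,h')=(gx,\;c(g,x)h'h^{-1}),\qquad (g,h)(g',y)=(gg'd(h,y)^{-1},\;hy)
\]
for cocycles $c$ and $d$. Gauging $c$ or $d$ is a change of coordinates. If $G$ has Property (T), then so does $H$. See \cite{BFS,KKR} for this and for the measure theoretic foundations.

Stably orbit equivalent actions $G\curvearrowright X$ and $H\curvearrowright Y$ arise from a coupling. Indeed, the common relation on $X_0\cong Y_0$ has natural cocycles into $G$ and $H$, and $\Omega$ is the quotient of $G\times X_0\times H$ by the resulting skew product relation. By the Campbell formula, \emph{if $\lambda_G$ and $\lambda_H$ are the intensity measures of $X_0$ and $Y_0$, then $\mu$ and $\nu$ are both probability measures.}

If $Z\to X$ is a measure preserving extension, we pull $c$ back to $Z$. Then $Z\times H$ is again a coupling, isomorphic to $G\times W$ for an extension $W\to Y$ of $H$-spaces. The space $W$ is ergodic if and only if $Z$ is.

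Let $\fs$ be a real semisimple Lie algebra without compact ideals, and let $S=\Aut(\fs)^\circ$. We use the Borel density theorem in Furstenberg's form \cite{Fur}: if $E$ is a finite dimensional representation of $S$, then every $S$-invariant probability measure on $\PP(E)$ is carried by the fixed points. In particular,
\begin{equation}\label{borel}
\text{$\delta_1$ is the only probability measure on $\Aut(\fs)$ invariant under conjugation by $S$.}
\end{equation}

\begin{lem}\label{transfer}
Let $Z$ and $W$ be as above.
\begin{enumerate}
\item[(a)] Let $q:H\to\Aut(\fs)$ be a continuous homomorphism whose image contains $S$, and let $E$ be a finite dimensional representation of $q(H)$. Every $c$-equivariant map $Z\to\Prob(\PP(E))$ takes values in the measures carried by $S$-fixed points. In particular, an equivariant field of subspaces of $\fs$ consists of ideals, and a conjugation equivariant field of probability measures on $\Aut(\fs)$ equals $\delta_1$.
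\item[(b)] Let $V$ be a finite dimensional representation of $H$. The cohomology of cocycles $b:G\times Z\to V$ twisted by $c$ is isomorphic to that of cocycles $b':H\times W\to V$. Here the cocycle identities are
\[
b(gg',z)=b(g,g'z)+c(g,g'z)b(g',z),\qquad b'(hh',w)=b'(h,h'w)+h\,b'(h',w).
\]
Classes pulled back from $X$ correspond to classes pulled back from $Y$.
\item[(c)] Suppose that $X$ is mixing and that $Z=X\times X$ extends the first coordinate. If $J<H$ is closed and noncompact, then every $J$-invariant function on $W\times_YW$ is a function on $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $f$ is $c$-equivariant, then $(z,h)\mapsto h^{-1}f(z)$ is $G$-invariant and $H$-equivariant. Its average over $W$ is an $S$-invariant measure, to which Borel density applies.

(b) Let $M$ be the $G\times H$-module of measurable functions $Z\times H\to V$. The two cohomology groups are $H^1(G,M^H)$ and $H^1(H,M^G)$. Each of $G$ and $H$ acts on the coupling by translation of a direct factor, so $H^1(G,M)=H^1(H,M)=0$. Inflation therefore identifies both groups with $H^1(G\times H,M)$. This is natural in $Z$.

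(c) We have $W\times_YW=Y\times X^2$, where $h$ acts on $X^2$ by $d(h,y)$. The representation of $H$ on $L^2(\Omega)$ is a multiple of the regular one, so its coefficients vanish at infinity. Applied to indicators of sets $Q\times Y$ with $Q\subset G$ compact, this shows that $d(h,\cdot)\to\infty$ in measure as $h\to\infty$. Since $X^2$ is mixing, the coefficients of $H$ on $L^2(Y\times X^2)\ominus L^2(Y)$ vanish at infinity too.
\end{proof}

\subsection{The layers of a Lie group}

Let $H$ be a Lie group with Lie algebra $\fh$, radical $\fr$ and nilradical $\fn$. Let $N$ be the closed connected normal subgroup with Lie algebra $\fn$. Let $\fs$ be the quotient of $\fh/\fr$ by its compact ideals, and let $q:H\to\Aut(\fs)$ be the adjoint action. Then $q(H^\circ)=S$, which has finite index in $\Aut(\fs)$, and the kernel of $q$ on $H^\circ$ is amenable.

\begin{defn}
A \emph{layer} of $H$ is a quotient $B=B'/B''$ of closed normal subgroups of $H$. It is \emph{isometric} if $H$ preserves an inner product on its Lie algebra. It is \emph{linear} if $B''<B'$ are connected subgroups of $N$ and $B$ is a vector group on which $N$ acts trivially, while $H$ acts irreducibly and with unbounded image.
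\end{defn}

An isometric layer has a bi-invariant Riemannian metric which is invariant under conjugation by $H$. We truncate its distance function at $1$, placing distinct components at distance $1$. Discrete layers such as $H/H^\circ$ are isometric.

\begin{lem}\label{series}
If $H$ has no nontrivial normal torus, then $N$ is simply connected, and there is a series $\ker q=B_0>B_1>\dots>B_k=1$ of closed normal subgroups of $H$ whose layers are isometric or linear.
\end{lem}

\begin{proof}
The maximal compact subgroup of $N$ is a characteristic torus, so it is trivial. Put $B_1=N$. Since $[\fh,\fr]\subset\fn$, the Lie algebra of $B_0/N$ is the sum of its centre $\fr/\fn$ and a compact semisimple ideal. Automorphisms permute the finitely many weights of $\fr$ on its complexification, and the common kernel of these weights is $\fn$. So $H$ acts on $\fr/\fn$ through a finite group. It acts on the other summand through a compact group. Hence $B_0/N$ is isometric. For the remaining terms, refine the lower central series of $N$ by composition series of $H$-modules.
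\end{proof}

\section{Cocycles with values in a vector space}\label{linear}

\subsection{A logarithmic moment}

\begin{prop}\label{moment}
Let $H$ be an lcsc group with Property (T), let $H\curvearrowright(W,\nu)$ be ergodic and pmp, and let $V$ be any finite dimensional real representation of $H$. Then every cocycle $b:H\times W\to V$ is cohomologous to one for which $\log(1+|b(h,\cdot)|)$ is integrable for every $h\in H$.
\end{prop}

The representation distorts distances in $V$, but each element distorts them only by a bounded factor. This distortion disappears in a limit where we record only whether two points are very far apart, and Property (T) applies to that limit. Limits of rescaled actions are used in a similar way in \cite{Sh,FM}.

\begin{proof}
Fix a Euclidean norm on $V$ and an admissible measure $m$. Write $df(h,w)=f(hw)-hf(w)$ and
\[
\En(b)=\iint\min(1,|b(s,w)|^2)\,dm(s)\,d\nu(w).
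\]
For every compact $Q\subset H$ there is a constant $C_Q$, independent of $b$, with
\begin{equation}\label{local}
\int\min(1,|b(h,w)|^2)\,d\nu(w)\le C_Q\,\En(b)\qquad(h\in Q).
\end{equation}
Indeed, the square root $\ell(h)$ of the left side satisfies $\ell(hh')\le\ell(h)+\max(1,\|h\|)\ell(h')$. This bounds $\int\ell\,dm^{*k}$ by a multiple of $\En(b)^{1/2}$. Now write $h=(hs)s^{-1}$ and average over $s\sim m$; the law of $hs$ is bounded by a multiple of some $m^{*k}$.

\medskip\noindent\textbf{Claim.} There is $M>1$ such that whenever $\En(b)\le1/M$, some $f:W\to V$ satisfies
\[
\nu(f\ne0)\le M\En(b)\qquad\text{and}\qquad\En\big((b+df)/M\big)\le\En(b)/2.
\]

\medskip
Assume the claim. Rescale $b$ so that $\En(b)\le1/M$, and apply the claim repeatedly. We get $b_0=b$ and $b_{j+1}=b_j+df_j$, with $\En(b_j/M^j)\le2^{-j}/M$ and $\nu(f_j\ne0)\le2^{-j}$. Almost everywhere the sum $f=\sum f_j$ has finitely many nonzero terms, and
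\[
(m\times\nu)\big(|b+df|>M^j\big)\le5\cdot2^{-j}.
\]
So $\log(1+|b+df|)$ is integrable for $m\times\nu$. The argument for \eqref{local} then gives integrability for every $h$.

It remains to prove the claim. Suppose that $b_n$ is a counterexample for $M=n$, and put $\e_n=\En(b_n)\in(0,1/n]$. Fix a free ultrafilter $\mathcal U$.

\emph{Step 1: an isometric action.} Omitting $n$ from the notation, put $F_w(h)=h^{-1}b_n(h,w)$. Then
\begin{equation}\label{shift}
F_w(hs)=s^{-1}F_{sw}(h)+F_w(s).
\end{equation}
Choose a continuous map $\iota$ from $V$ to a Hilbert space with $\langle\iota(v),\iota(v')\rangle=e^{-|v-v'|^2}$. Define
\[
K_{n,L}(h,h')=\e_n^{-1}\int\Big(1-e^{-|F_w(h)-F_w(h')|^2/L^2}\Big)\,d\nu(w).
\]
These kernels decrease in $L$. By \eqref{local} they are bounded on compact sets, uniformly in $n$ and $L\ge1$. So for real $u,u'\in C_c(H)$ the limit
\[
K(u,u')=\lim_{L\to\infty}\lim_{n\to\mathcal U}\iint K_{n,L}(h,h')u(h)u'(h')\,dh\,dh'
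\]
exists. If $\|s^{\pm1}\|\le\kappa$, then \eqref{shift} gives
\[
K_{n,\kappa L}(h,h')\le K_{n,L}(hs,h's)\le K_{n,L/\kappa}(h,h').
\]
Hence $K$ is invariant under right translation, first for nonnegative $u,u'$ and then by linearity. If $\int u=0$, then
\[
-\iint K_{n,L}\,u\otimes u=\e_n^{-1}\int\Big\|\int\iota(F_w(h)/L)\,u(h)\,dh\Big\|^2d\nu(w)\ge0.
\]
Thus $-K$ is a squared Hilbert pseudometric on the affine space $\{\int u=1\}$. Right translation acts isometrically on its separated completion. The action is continuous by the local bound on the kernels.

By Property (T) there is a fixed point, so the action is an orthogonal representation. Its $m$-averaging operator is a self-adjoint contraction which does not have the eigenvalue $-1$, and it sends $m^{*k}$ to $m^{*(k+1)}$. So $m^{*k}$ converges to a fixed point.

\emph{Step 2: concentration.} Let $\delta>0$, and let $\kappa\ge1$ bound $\|s\|$ on the support of $m$. Put
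\[
\zeta_{s,w}=\int\iota(F_w(hs)/L)\,dm^{*k}(h),\qquad\zeta_w=\zeta_{1,w},\qquad r_L(w)=\|\zeta_w\|.
\]
We can choose $k$, and then $L$, so that for $\mathcal U$-almost all $n$,
\[
\iint\|\zeta_{s,w}-\zeta_w\|^2\,dm\,d\nu\le\delta\e_n,\qquad\int\big(r_{\kappa L}^2-r_{L/\kappa}^2\big)\,d\nu\le\delta\e_n.
\]
The first inequality comes from Step 1; the limits commute with the integral over $s$ by equicontinuity. The second holds because $\int(1-r_L^2)\,d\nu=\e_n\iint K_{n,L}\,dm^{*k}dm^{*k}$ and the limit defining $K(m^{*k},m^{*k})$ exists. This formula also shows that $\int r_L\,d\nu\to1$ as $n\to\infty$.

By \eqref{shift}, both $\|\zeta_{s,w}\|$ and $r_L(sw)$ lie between $r_{L/\kappa}(sw)$ and $r_{\kappa L}(sw)$. Therefore
\[
\iint|r_L(sw)-r_L(w)|^2\,dm\,d\nu\le4\delta\e_n.
\]
By \eqref{gap} and Chebyshev's inequality, $\nu(r_L<0.99)\le C_1\delta\e_n$ for $\mathcal U$-almost all $n$, with $C_1$ independent of $\delta$. Call $(s,w)$ \emph{good} if $r_L(w),r_L(sw)\ge0.99$ and $\|\zeta_{s,w}-\zeta_w\|\le0.01$. The other pairs have measure at most $(2C_1+10^4)\delta\e_n$. We fix $\delta$ so that this is at most $\e_n/4$.

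\emph{Step 3: the gauge.} Suppose that $r_L(w)\ge0.99$. The $m^{*k}$-average of $\langle\zeta_w,\iota(F_w(h)/L)\rangle$ is $r_L(w)^2>0.98$. So we can choose $f(w)\in V$ measurably with $\langle\zeta_w,\iota(f(w)/L)\rangle\ge0.98$, taking $f(w)=0$ whenever that is allowed. For all other $w$ put $f(w)=0$. By Markov's inequality and \eqref{local},
\[
\nu(f\ne0)\le50\int\big(1-\langle\zeta_w,\iota(0)\rangle\big)\,d\nu\le C_2\e_n,
\]
where $C_2$ does not depend on $n$.

Let $(s,w)$ be good. Then $\langle\zeta_{s,w},\iota(f(w)/L)\rangle\ge0.97$. So each of the inequalities
\[
|F_w(hs)-f(w)|\le L,\qquad|F_{sw}(h)-f(sw)|\le L
\]
holds with $m^{*k}$-probability greater than $1/2$, and some $h$ satisfies both. By \eqref{shift},
\[
(b_n+df)(s,w)=s\big(F_w(hs)-f(w)\big)-\big(F_{sw}(h)-f(sw)\big),
\]
which has norm at most $R=(\kappa+1)L$. Split the good pairs according to whether $f(w)=f(sw)=0$. This gives
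\[
\En\big((b_n+df)/n\big)\le\e_n/4+(R/n)^2(1+2C_2)\e_n.
\]
For large $n$ this contradicts the choice of $b_n$.
\end{proof}

\subsection{A Mautner argument}

\begin{prop}\label{mautner}
Let $H$ be a Lie group with Property (T) and no nontrivial normal torus, and let $V$ be a linear layer of $H$. Let $W\to Y$ be an extension of ergodic pmp $H$-spaces satisfying the conclusion of Lemma \ref{transfer}(c). Then every cocycle $b:H\times W\to V$ is cohomologous to one pulled back from $Y$.
\end{prop}

\begin{proof}
Call a function on $W$ \emph{basic} if it is pulled back from $Y$. We first record an extension principle. Let $J\lhd J'$ be closed subgroups of $H$, with $J$ noncompact. Let $\beta$ be a cocycle of $J'$ into a representation on which $J$ acts trivially. \emph{If $\beta$ is basic on $J$, then it is basic on $J'$.} Indeed, for $h\in J'$ and $j\in J$ the function
\[
\beta(h,jw)-\beta(h,w)=\beta(hjh^{-1},hw)-h\beta(j,w)
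\]
is basic. So $\beta(h,w_1)-\beta(h,w_2)$ is $J$-invariant on $W\times_YW$, and hence is a function on $Y$. Being antisymmetric, it vanishes.

Some $g\in H$ has an eigenvalue on $V$ off the unit circle. Otherwise the trace would be bounded on $H$. The trace form is nondegenerate on the simple algebra spanned by the image of $H$, so that image would be bounded. By Property (T), $|\det|=1$ on $H$. So any such $g$ has eigenvalues on both sides of the unit circle.

Consequently there are $\xi\in V^*\setminus\{0\}$ with $\xi\circ g^{-n}\to0$ exponentially fast, and $x\in\fn\setminus\{0\}$ with $\Ad(g^n)x\to0$. The functionals $\xi$ that arise in this way, as $g$ varies, span an $H$-invariant subspace. By irreducibility they span $V^*$.

Gauge $b$ as in Proposition \ref{moment}, and fix $g,\xi,x$ as above. By Borel--Cantelli, $|b(g,g^kw)|$ grows subexponentially in $k$. Hence
\[
f_n(w)=\xi\big(g^{-n}b(g^n,w)\big)=\sum_{k=0}^{n-1}\xi\big(g^{-k-1}b(g,g^kw)\big)
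\]
converges almost everywhere to a function $f$. Let $v\in J=\exp(\RR x)$ and put $v_n=g^nvg^{-n}$. Expand both sides of $b(g^nv,w)=b(v_ng^n,w)$. Since $v_n$ acts trivially on $V$, we get
\[
\xi(b(v,w))=\xi\big(g^{-n}b(v_n,g^nw)\big)+f_n(w)-f_n(vw).
\]
The $v_n$ stay in a compact set, so the functions $b(v_n,\cdot)$ are tight, by \eqref{local} applied to small multiples of $b$. The first term on the right therefore tends to $0$ in measure. Thus $\xi(b(v,w))=f(w)-f(vw)$.

So the real valued cocycle $\xi\circ b$ of $N$ can be gauged to vanish on $J$. Since $N$ is simply connected and nilpotent, $J$ is closed, noncompact and subnormal in $N$. By the extension principle the gauged cocycle is basic on $N$. Doing this for a basis of $V^*$, we gauge $b$ to be basic on $N$. One more application of the principle, to $N\lhd H$, finishes the proof.
\end{proof}

\section{The semisimple quotient}\label{semisimple}

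In this section a \emph{simple group} is a connected, noncompact, centre-free simple Lie group. We need the following known theorem.

\begin{thm}[Cocycle superrigidity for simple groups]\label{zimmer}
Let $S$ and $L$ be simple groups, where $S$ has Property (T). Let $a:S\times W\to L$ be a cocycle over an ergodic pmp action which is not cohomologous into a proper algebraic subgroup. If $S$ has rank one, assume also that $\sup_{s\in Q}\log^+\|a(s,\cdot)\|\in L^2(W)$ for every compact $Q\subset S$. Then $a$ is cohomologous in $\Aut(\fl)$ to an isomorphism $S\to L$.
\end{thm}

In higher rank this is Zimmer's theorem \cite[Theorem 5.2.5]{Z84}. In rank one it is the Zariski dense case of \cite[Theorem 1.3]{FH}, which builds on the treatment of semisimple targets by Corlette--Zimmer \cite{CZ} and Korevaar--Schoen. Our cocycles are only measurable, so we must first arrange the integrability hypothesis.

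\subsection{Integrability in rank one}

\begin{lem}\label{integrable}
Let $S$ be $\mathrm{PSp}(n,1)$ with $n\ge2$, or $F_4^{-20}$, and let $S\curvearrowright(W,\nu)$ be ergodic and pmp. Every cocycle $a$ from $S\times W$ to a simple group $L$ is cohomologous to one satisfying the integrability hypothesis of Theorem \ref{zimmer}.
\end{lem}

\begin{proof}
We take $a$ Borel, with the cocycle identity holding everywhere \cite[Appendix B]{Z84}. For $l\in L$ put $|l|=\log\max(\|l\|,\|l^{-1}\|)$. Normalise the symmetric space $S/K$ to have curvature in $[-4,-1]$, and put $|g|=d(o,go)$ for $g\in S$. We use two facts, for $r\ge2$.
\begin{enumerate}
\item[(i)] Any two points of the shell $r\le d(o,\cdot)\le r+1$ are joined inside the shell by a path of length $O(e^r)$. Indeed, the horizontal distribution on the unit sphere is bracket generating, and radial projection to radius $r$ stretches horizontal curves by $O(e^r)$.
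\item[(ii)] Let $\tau$ be a bi-$K$-invariant probability measure on $\{|g|\ge r-1\}$. Put $Au(w)=\int u(gw)\,d\tau(g)$ and $\EE u=\int u\,d\nu$. Then $\|A-\EE\|_{L^2}=O(e^{-2r})$. This is Kostant's gap \cite{Kos}: the spherical complementary series ends at the parameter $2n-1$, respectively $5$, while the trivial representation has parameter $2n+1$, respectively $11$. Interpolation with $L^\infty$ gives $\|A-\EE\|_{L^3}=O(e^{-4r/3})$.
\end{enumerate}
The gain in (ii) beats the loss in (i), and we exploit this by repeated gauging.

Let $\beta$ be normalised Haar measure on $\{r\le|g|\le r+1\}$. Fix $\delta\in(0,1)$, independent of $r$, such that right translation by any $s$ with $|s|\le\delta$ changes the $\beta$-measure of every set by less than $1/2$. In analogy with \cite{Haj}, call $u:W\to[0,\infty)$ a \emph{gradient} of $a$ if
\[
|a(s,w)|\le u(w)+u(sw)\qquad\text{for all $w$ and all $|s|\le\delta$.}
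\]
Suppose that $f:W\to L$ and $u$ satisfy
\begin{equation}\label{median}
\beta\big\{g\;\big|\;|a(g,w)f(w)^{-1}|\le u(w)\big\}\ge9/10\qquad\text{for all }w.
\end{equation}
Then $u$ is a gradient of $a$ gauged by $f$. Indeed, some $g$ belongs to this set for $sw$ while $gs$ belongs to it for $w$, and $a(gs,w)=a(g,sw)a(s,w)$. Taking $f=1$ shows that a gradient always exists.

\emph{One step.} Let $u$ be a gradient of $a$, and let $g,g'$ be independent with law $\beta$. Define $u'(w)$ as the least number that bounds $|a(g,w)a(g',w)^{-1}|$ with probability at least $9/10$. By Fubini's theorem and Borel selection, \eqref{median} holds for $u'$ and some $f$.

By (i) we can join $g$ to $g'$ by a random chain $g_1,\dots,g_p$, with $|g_{i+1}g_i^{-1}|\le\delta$ and a fixed number $p\asymp e^r$ of terms. We can arrange that every $g_i$ has a bi-$K$-invariant law with bounded density, supported in $\{r-1\le|\cdot|\le r+2\}$. To do so, take an independent uniform $k\in K$, join $gk^{-1}$ to $g'k^{-1}$ with steps of size at most $\delta/3$, and translate back by $k$. Then multiply the interior terms on the left by independent uniform elements of $\{|\cdot|\le\delta/3\}$.

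Let $\tau$ be the average of the laws of the $g_i$, and put $D=20p$. We have $|a(g,w)a(g',w)^{-1}|\le2\sum_iu(g_iw)$, and the left side is at least $u'(w)$ with probability at least $1/10$. Truncating and taking expectations gives
\begin{equation}\label{step}
u'\wedge t\le D\,A(u\wedge t)\qquad(0<t\le\infty).
\end{equation}
By (ii) we can fix $r$ so large that
\[
16D^2\|A-\EE\|_{L^2}^2\le(2D)^{-1.95},\qquad D\|A-\EE\|_{L^3}\le D^{-1/4}.
\]
Iterating the step produces cocycles $a_j$ with gradients $u_j$, where $a_{j+1}$ is $a_j$ gauged by $f_j$.

\emph{Patching.} Suppose that $t_j$ is an increasing geometric sequence with $\nu(u_j>t_j)=O(t_j^{-\gamma})$. We claim that $a$ is then cohomologous to a cocycle with a gradient in $L^{\gamma'}$ for all $\gamma'<\gamma$.

Each $g$ in the support of $\beta$ is a product of boundedly many elements of size at most $\delta$. So $\nu(|a_j(g,\cdot)|>Ct_j)=O(t_j^{-\gamma})$, uniformly in $g$, for some constant $C$. Together with \eqref{median} this gives $\nu(|f_j|>C't_j)=O(t_j^{-\gamma})$. Let $j(w)$ be the least index from which on $u_j(w)\le t_j$ and $|f_j(w)|\le C't_j$. Then $\nu(j(w)>j)=O(t_j^{-\gamma})$. Gauge $a$ by $f_{j(w)-1}(w)\cdots f_0(w)$. Compare the result with $a_j$ for $j=\max(j(w),j(sw))$ and sum a geometric series. This shows that a constant multiple of $t_{j(w)}$ satisfies the gradient inequality wherever it is finite. The exceptional null set is harmless, since applying the step once more gives a gradient that is finite everywhere and, by \eqref{step}, has the same integrability. This proves the claim.

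\emph{First round.} Choose $t_0$ with $\nu(u_0>t_0)\le1/(4D)$, and put $t_j=(2D)^jt_0$. By \eqref{step} with $t=t_{j+1}$, the inequality $u_{j+1}>t_{j+1}$ forces $A1_{\{u_j>t_j\}}\ge1/(2D)$. Chebyshev's inequality and induction give
\[
\nu(u_{j+1}>t_{j+1})\le(2D)^{-1.95}\,\nu(u_j>t_j).
\]
After patching, we may start again with $u_0\in L^{1.9}$.

\emph{Second round.} Now \eqref{step} gives $\|u_j\|_1\le D^j\|u_0\|_1$ and
\[
\|u_{j+1}\wedge t\|_3\le D^{-1/4}\|u_j\wedge t\|_3+D^{j+1}\|u_0\|_1.
\]
So $\|u_j\wedge t\|_3\le D^{-j/4}\|u_0\wedge t\|_3+O(D^j)$, and $\|u_0\wedge t\|_3^3=O(t^{1.1})$. For $t_j=D^{4j}$ we obtain
\[
\nu(u_j>t_j)=O\big(D^{-3j/4}t_j^{-1.9}+D^{3j}t_j^{-3}\big)=O(t_j^{-2.05}).
\]
After patching we have a gradient $u\in L^2$. A final step gives a gradient $u'\le DAu$. Since $\tau$ has bounded density and compact support, $\sup_{s\in Q}u'(sw)$ is bounded by a multiple of $\int_{Q'}u(gw)\,dg$ for some compact $Q'$. This function lies in $L^2$. Writing $s$ as a product of boundedly many small elements now bounds $\sup_{s\in Q}|a(s,w)|$.
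\end{proof}

\subsection{Self-couplings of connected groups}

The next proposition is a form of what Bader, Furman and Sauer \cite{BFS} call tautness. The treatment of normal subgroups follows Zimmer \cite{Z81}.

\begin{prop}\label{taut}
Let $J$ be a connected unimodular Lie group. Let $q:J\to S=\Aut(\fs)^\circ$ be a continuous surjection with amenable kernel, where $S$ has Property (T). For every coupling $\Sigma$ of $J$ with itself, there is a unique measurable map $\Psi:\Sigma\to\Aut(\fs)$ with
\[
\Psi((h_1,h_2)\omega)=q(h_1)\Psi(\omega)q(h_2)^{-1}.
\]
\end{prop}

\begin{proof}
If $\Psi$ and $\Psi'$ are two such maps, then $\Psi'\Psi^{-1}$ is invariant under the second copy of $J$ and conjugation equivariant under the first. It is trivial by \eqref{borel}.

For existence, write $\Sigma=W\times J$ and let $a:J\times W\to S$ be the coupling cocycle composed with $q$. If $\phi:W\to\Aut(\fs)$ gauges $a$ to $q$, then $\Psi(w,h)=\phi(w)q(h)$ works. Two cocycles that are cohomologous on almost every ergodic component are cohomologous \cite{FMW}. So we may assume that $W$ is ergodic.

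Write $S=S_1\times\dots\times S_k$ with simple factors. Let $L$ be one of them, and $a_L$ the corresponding coordinate of $a$. Call a closed normal subgroup $J'\lhd J$ \emph{large} if there is no $J'$-equivariant map for $a_L$ from a $J'$-invariant set of positive measure to $\Prob(\PP(E))$, for any nontrivial irreducible representation $E$ of $L$. The group $J$ is large by Lemma \ref{transfer}(a). The amenable group $\ker q$ is not large, since it fixes a point in the compact convex set of maps $W\to\Prob(\PP(\fl))$.

\emph{If $J'$ is not large, then $a_L$ can be gauged to be trivial on $J'$.} To see this, consider all $J'$-equivariant maps $f:W\to\Prob(\PP(E))$, for all finite dimensional representations $E$. Partially defined maps can be extended after adding a trivial summand to $E$, and finitely many maps can be combined using tensor products. For the action of $L$ on $\Prob(\PP(E))$, stabilisers are algebraic and orbits are locally closed \cite[Section 3.2]{Z84}.

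Let $L_w$ be the essential intersection of the stabilisers of the $f(w)$. It is attained by countably many maps $f$, and at each $w$ by finitely many of them. For $h\in J$, the map $w\mapsto a_L(h,w)^{-1}f(hw)$ is again $J'$-equivariant. So $w\mapsto L_w$ is equivariant under all of $J$. By Lemma \ref{transfer}(a) and ergodicity, its Lie algebra is always $0$ or always $\fl$. The latter is impossible since $J'$ is not large. So $L_w$ is finite, and Lemma \ref{transfer}(a) applied to its uniform measure gives $L_w=1$. Thus on each of countably many $J'$-invariant sets covering $W$, some $f$ takes values in free orbits. A Borel transversal for these orbits provides the gauge.

Now put $J_i=q^{-1}(S_1\times\dots\times S_i)$, and let $i\ge1$ be least such that $J_i$ is large. Gauge $a_L$ to be trivial on $J_{i-1}$. For $j\in J_{i-1}$ we then have
\[
a_L(h,jw)=a_L(hj,w)=a_L(hjh^{-1},hw)\,a_L(h,w)=a_L(h,w).
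\]
So $a_L$ descends to a cocycle of $S_i\times\dots\times S_k$ over the space of $J_{i-1}$-ergodic components.

On almost every $S_i$-ergodic component, its restriction to $S_i$ is not cohomologous into a proper algebraic subgroup. Otherwise Chevalley's theorem and measurable selection would contradict the largeness of $J_i$. So Theorem \ref{zimmer} applies on these components, with Lemma \ref{integrable} in rank one. All isomorphisms $S_i\to L$ are conjugate under $\Aut(\fl)$. Hence, after gauging in $\Aut(\fl)$, we have $a_L(s,w)=\sigma_L(s)$ for all $s\in S_i$ and one isomorphism $\sigma_L$. For $s'$ in another factor,
\[
a_L(s',sw)=\sigma_L(s)\,a_L(s',w)\,\sigma_L(s)^{-1},
\]
so $a_L(s',w)=1$ by \eqref{borel}.

Doing this for every $L$, we gauge $a$ to $\sigma\circ q$, where $\sigma:S\to S$ is a homomorphism that maps onto each simple factor. The Lie algebra of $\sigma(S)$, moved by the gauge, is an $a$-equivariant field of subspaces. By Lemma \ref{transfer}(a) it is an ideal, so it equals $\fs$. Thus $\sigma$ is an automorphism of $S$, that is, conjugation by an element of $\Aut(\fs)$.
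\end{proof}

\section{Superrigidity}\label{superrigidity}

In this section $G$, $X$ and $H$ are as in Theorem \ref{main}, and $c:G\times X\to H$ is the cocycle of a coupling $\Omega$. In particular $H$ has Property (T). Put $Z=X\times X$, and let $c_t(g,z)=c(g,\mathrm{pr}_1(\alpha_tz))$. Thus $c_0$ and $c_1$ are the pullbacks of $c$ from the two coordinates.

\subsection{Untwisting one layer}

The three lemmas of this subsection adapt the arguments of Popa \cite{Popa} and Furman \cite{F07}.

\begin{lem}\label{trivial}
Let $B$ be an isometric or linear layer of $H$. Let $\Phi$ be a map from an ergodic pmp space to $B$ which is equivariant for conjugation by an $H$-valued cocycle. In the linear case, assume that the action of this cocycle on $B$ does not depend on the point. If $1$ is in the essential range of $\Phi$, then $\Phi=1$.
\end{lem}

\begin{proof}
In the isometric case the distance from $\Phi$ to $1$ is invariant. It is therefore constant, and so zero. In the linear case the law of $\Phi$ is invariant under a group of linear maps. On the span of its support, the linear maps preserving this law form a compact group. So there is an invariant norm on that span, and the same argument applies.
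\end{proof}

\begin{lem}\label{four}
Let $\bar c$ and $\tilde c$ be cocycles of $G\curvearrowright X$ into an lcsc group, and suppose that
\[
\bar c(g,y)=\phi(gx,gy)\,\tilde c(g,x)\,\phi(x,y)^{-1}.
\]
Define a map on $X^4$ by
\[
\Phi=\phi(x_1,y_1)\,\phi(x_1,y_2)^{-1}\phi(x_2,y_2)\,\phi(x_2,y_1)^{-1}.
\]
Then $\Phi$ is equivariant for conjugation by $\bar c(g,y_1)$, and $1$ is in its essential range. If $\Phi=1$, then $\bar c$ is cohomologous to a continuous homomorphism.
\end{lem}

\begin{proof}
Equivariance is a direct computation. The map $x\mapsto\phi(x,\cdot)$ takes values in a space which is separable and metrisable for convergence in measure. With positive probability, $\phi(x_1,\cdot)$ and $\phi(x_2,\cdot)$ are both as close as we like to one point of its essential range. For such pairs $\Phi$ is close to $1$ in measure.

If $\Phi=1$, fixing generic $x_2$ and $y_2$ gives $\phi(x,y)=u(y)v(x)$. Then
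\[
u(gy)^{-1}\bar c(g,y)u(y)=v(gx)\tilde c(g,x)v(x)^{-1}.
\]
Both sides therefore depend only on $g$. They define a measurable homomorphism, which is automatically continuous.
\end{proof}

\begin{lem}\label{layerstep}
Let $B=B'/B''$ be an isometric or linear layer. If $c$ is a homomorphism modulo $B'$, then it can be gauged to be a homomorphism modulo $B''$.
\end{lem}

\begin{proof}
Write $\bar c$ and $\bar c_t$ for the reductions modulo $B''$. It suffices to find $\tilde c$ and a $B$-valued map $\phi$ as in Lemma \ref{four}. Indeed, $X^4$ is ergodic, so Lemma \ref{trivial} then gives $\Phi=1$, and the resulting gauge lifts to $H$ by a Borel section.

Suppose that $B$ is linear. Then $b=\bar c_1\bar c_0^{-1}$ is a $B$-valued cocycle on $Z$, twisted by $c_0$. By Lemma \ref{transfer}(b),(c) and Proposition \ref{mautner}, it is cohomologous to a cocycle $\tilde b$ which depends only on the first coordinate. Take $\tilde c=\tilde b\,\bar c$.

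Suppose that $B$ is isometric. For $s,t\in[0,1]$ let $G$ act on $Z\times B$ by
\[
g(z,b)=\big(gz,\;\bar c_t(g,z)\,b\,\bar c_s(g,z)^{-1}\big).
\]
This is well defined because $c_s$ and $c_t$ agree modulo $B'$. It is isometric on the fibres, so it preserves the measure. Choose $r>0$ so small that nonempty subsets of $B$ of diameter at most $2r$ have unique circumcentres. Let $\xi_0$ be the normalised indicator of $Z\times U$, where $U$ is the ball of radius $r$ about $1$.

The element $g$ moves $U$ to the ball about $\bar c_t(g,z)\bar c_s(g,z)^{-1}$, and this point tends to $1$ in measure as $t\to s$. By \eqref{gap}, for $t$ near $s$ there is an invariant unit vector $\xi\in L^2(Z\times B)$ close to $\xi_0$. By ergodicity almost every $|\xi(z,\cdot)|^2$ is a probability density. The centres of the $r$-balls of mass greater than $1/2$ form an equivariant set of diameter at most $2r$. This set is nonempty with positive probability, hence almost surely. Its circumcentre gauges $\bar c_s$ to $\bar c_t$. Since $[0,1]$ is connected, a $B$-valued map gauges $\bar c_0$ to $\bar c_1$. Take $\tilde c=\bar c$.
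\end{proof}

\subsection{Untwisting the whole cocycle}

\begin{thm}\label{cocycle}
The cocycle $c$ is cohomologous to a continuous homomorphism $\rho:G\to H$.
\end{thm}

\begin{proof}
By Lemmas \ref{series} and \ref{layerstep}, it is enough to gauge $c$ so that $q\circ c$ is a homomorphism.

First apply Lemma \ref{layerstep} to $H/H^\circ$, so that $c_0$ and $c_1$ agree modulo $H^\circ$. Let
\[
\Delta=\{(h_1,h_2)\in H\times H\mid h_1H^\circ=h_2H^\circ\}.
\]
Let $G$ act on $Z\times\Delta$ through the cocycle $(c_0,c_1)$, and let $\Sigma$ be the quotient. The group $\Delta$ acts on $\Sigma$ by right multiplication by inverses. Dividing $Z\times\Delta$ by either copy of $H^\circ$ gives a coupling $Z\times H$ of $G$ and $H$. So $\Sigma$ is a coupling of $H^\circ$ with itself.

The group $S$ has finite index in $q(H)$, so it has Property (T). Let $\Psi$ be given by Proposition \ref{taut}. For $(k_1,k_2)\in\Delta$, the map $\omega\mapsto q(k_1)^{-1}\Psi((k_1,k_2)\omega)q(k_2)$ has the same equivariance as $\Psi$. By uniqueness, $\Psi$ is equivariant under all of $\Delta$. Hence it has the form
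\[
\Psi(z,h_1,h_2)=q(h_1)^{-1}\phi(z)^{-1}q(h_2).
\]
Its $G$-invariance says that $\phi$ gauges $q\circ c_0$ to $q\circ c_1$. The map $\Phi$ of Lemma \ref{four} is trivial, by Lemma \ref{transfer}(a) for the extension $X^4\to X$. Therefore
\[
q(c(g,x))=u(gx)\,\bar\rho(g)\,u(x)^{-1}
\]
for a homomorphism $\bar\rho$ and a map $u$, both with values in $\Aut(\fs)$.

The coset $q(H)u(x)$ is an equivariant function from $X$ to a finite $G$-set. It is constant because $X$ is mixing. After multiplying $u$ on the right by a constant and conjugating $\bar\rho$, both take values in $q(H)$. Now lift $u$ to $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Form the coupling $\Omega$. By Theorem \ref{cocycle}, we have $\Omega\cong X\times H$ with $g(x,h)=(gx,\rho(g)h)$. The representation of $G$ on $L^2(\Omega)$ is a multiple of the regular one. So the coefficients of the indicators of $X\times Q$, for compact $Q\subset H$, vanish at infinity. This says that $\rho$ is proper, so its kernel is compact and its image is closed. The quotient $Y=G\backslash(X\times H)$ is the induced action. It maps equivariantly onto $\rho(G)\backslash H$, which therefore has a finite invariant measure.
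\end{proof}

\section{Palm equivalence relations and their fundamental groups}\label{applications}

\subsection{Recovering the group}

\begin{proof}[Proof of Theorem \ref{classification}]
The condition is clearly sufficient. For the converse we prove slightly more: \emph{if any two cross-sections of the two Poisson actions have isomorphic relations, then some isomorphism $G\to H$ matches their intensity measures $\lambda_G$ and $\lambda_H$.}

Say that $H$ is a Lie group, and form the coupling $\Omega$, with $\mu$ and $\nu$ probability measures. The homomorphism $\rho$ of Theorem \ref{main} is a closed embedding, so $G$ is a Lie group too. Thus Theorem \ref{cocycle} also applies in the other direction and gives $\rho':H\to G$. The coordinate maps $\eta:\Omega\to H$ and $\gamma:\Omega\to G$ now satisfy
\[
\eta((g,h)\omega)=\rho(g)\eta(\omega)h^{-1},\qquad\gamma((g,h)\omega)=g\gamma(\omega)\rho'(h)^{-1}.
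\]
So $\psi=\eta^{-1}\cdot(\rho\circ\gamma)$ is a function on $Y$ with $\psi(hy)=h\,\psi(y)\,\rho\rho'(h)^{-1}$.

The map $\Phi=\psi(y_1)\psi(y_2)^{-1}$ on the ergodic space $Y^2$ is conjugation equivariant, and $1$ is in its essential range. By \eqref{borel} it takes values in $\ker q$. Applying Lemma \ref{trivial} to the successive layers of Lemma \ref{series} gives $\Phi=1$. So $\psi$ is constant, $\rho\rho'$ is an inner automorphism, and $\rho$ is an isomorphism.

Finally, $\rho^{-1}\circ\eta:\Omega\to G$ is $G$-equivariant and pushes the measure of $\Omega$ to $\rho^{-1}_*\lambda_H$. Every $G$-equivariant map $G\times Y\to G$ has the form $(g,y)\mapsto g\,e(y)$, so it pushes $\lambda_G\times\nu$ to $\lambda_G$. Hence $\rho_*\lambda_G=\lambda_H$.
\end{proof}

\subsection{The fundamental group}

\begin{proof}[Proof of Theorem \ref{fundamental}]
Let $0<t\le1$. A set of Palm measure $t$ is a cross-section with intensity measure $t\lambda$. If its relation is isomorphic to $\Rel(G,\lambda)$, then $t\in\Mod(G)$ by the statement just proved.

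Conversely, suppose that $\alpha_*\lambda=t\lambda$. Then $\alpha$ induces an isomorphism $\Rel(G,\lambda)\cong\Rel(G,t\lambda)$. Wilkens \cite{Wil} proved that the Poisson actions of all intensities on a nondiscrete noncompact lcsc group are isomorphic. So $\Rel(G,t\lambda)$ is the relation of a cross-section of the original action, with intensity measure $t\lambda$. It is therefore isomorphic to the restriction of $\Rel(G,\lambda)$ to a set of measure $t$. Thus the fundamental group is $\Mod(G)$.

Since $G/G^\circ$ is finitely generated, $\Aut(G)$ is a Lie group with countably many components \cite{Hoch}. So $\Mod(G)$ is countable or equal to $\RR_+$. Dilations of $\RR^3$ show that the second case occurs for $\RR^3\rtimes\mathrm{SL}_3(\RR)$. The countable groups are realised by the next proposition.
\end{proof}

\begin{prop}
For every countable subgroup $F<\RR_+$ there is a nondiscrete Lie group $G$ with Property (T), with no nontrivial compact normal subgroup, and with $\Mod(G)=F$.
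\end{prop}

\begin{proof}
Let $M$ be the base group of the wreath product $\ZZ\wr\ZZ$. It is free abelian on a basis $(e_i)_{i\in\ZZ}$. Choose a surjective homomorphism $\chi:M\to F$. Choose homomorphisms $\chi_1,\chi_2:M\to\RR_+$ so that all the numbers $\chi_1(e_i),\chi_2(e_i)$ are algebraically independent over $\QQ(F)$, and put $\chi_3=\chi/(\chi_1\chi_2)$. Then $(\chi_1,\chi_2,\chi_3)$ embeds the ring $\ZZ[M]$ as a subring $P\subset\RR^3$. It spans $\RR^3$ because the three characters are distinct.

Let $A=\ZZ[\ZZ\wr\ZZ]$. Define an additive map $\tau:A\to P$ by this embedding on $M$, and by zero on the other group elements. Then $\tau(au)=\tau(a)\tau(u)$ for $u\in M$. Consider triples $(w,v,z)$, where $w\in A^3$ is a row, $v\in A^3$ is a column and $z\in\RR^3$, with product
\[
(w,v,z)(w',v',z')=\big(w+w',\;v+v',\;z+z'+\tau(wv')\big).
\]
The elementary group $\mathrm{EL}_3(A)$ acts on this group by $g(w,v,z)=(wg^{-1},gv,z)$. Let $G$ be the semidirect product, with the central subgroup $\RR^3$ as its identity component.

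The discrete group $G/G^\circ=(A^3\oplus A^3)\rtimes\mathrm{EL}_3(A)$ is perfect. It has Property (T) because $A$ is a finitely generated ring \cite{EJ,Kas}. We have $[G,G]\cap G^\circ=P$, so $G/\overline{[G,G]}=\RR^3/\overline P$ is compact. By Serre's theorem on central extensions \cite[Theorem 1.7.11]{BHV}, $G$ has Property (T).

A finite normal subgroup of $G/G^\circ$ meets the torsion-free group $A^3\oplus A^3$ trivially. It therefore centralises this group, which is its own centraliser, and so it is trivial. Hence $G$ has no nontrivial compact normal subgroup.

For $u\in M$, the map $(w,v,z)\mapsto(w,vu,z\tau(u))$ extends to an automorphism of $G$, with determinant $\chi(u)$ on $\RR^3$. Thus $F\subset\Mod(G)$.

Conversely, an automorphism of $G$ acts on $\RR^3$ by a matrix $T$ with $TP=P$. We show that $T$ is diagonal. Let $\{j,k,l\}=\{1,2,3\}$, and let $\mathbb K$ be the field generated by $F$ and $\chi_j(M)$. The number $x=\chi_k(e_0)$ is transcendental over $\mathbb K$, and $\chi_l(e_0)=\kappa/x$ with $\kappa\in\mathbb K^\times$. The $j$th coordinate of $T\tau(e_0^n)$ lies in $\mathbb K$. So for all $n$,
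\[
s_n=T_{jk}x^n+T_{jl}(\kappa/x)^n\in\mathbb K+T_{jj}\mathbb K.
\]
Hence the numbers $s_{n+1}-(\kappa/x)s_n=T_{jk}(x-\kappa/x)x^n$ span a finite dimensional space over $\mathbb K$. This forces $T_{jk}=0$.

So $T$ is multiplication by $T(1,1,1)$, which is a unit of $P\cong\ZZ[M]$. The only units are $\pm\tau(u)$ with $u\in M$. Therefore $|\det T|=\chi(u)\in F$.
\end{proof}

\subsection{Von Neumann algebras}

\begin{proof}[Proof of Theorem \ref{wstar}]
Each crossed product is an amplification of the von Neumann algebra of a cross-section relation \cite[Section 4]{KPV}. By \cite[Theorem A]{BDV}, the factor $L^\infty(X)\rtimes G$ has a unique Cartan subalgebra up to unitary conjugacy. So $H\curvearrowright Y$ is ergodic and stably orbit equivalent to $G\curvearrowright X$.

For our groups $\Aut(\mathfrak g)=G$, and Proposition \ref{taut} says that $G$ is taut. By \cite[Theorem 2.6]{BFS}, every unimodular lcsc group that has a coupling with $G$ then admits a continuous homomorphism to $G$ with compact kernel and closed image. So $H$ is isomorphic to a closed subgroup of $G$, and in particular it is a Lie group. Theorem \ref{main} gives a closed embedding $\rho:G\to H$ from which $Y$ is induced. Comparing dimensions, and using that $G$ is connected, shows that $\rho$ is onto.
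\end{proof}

We used the Lie structure of $H$ to obtain a finite series of layers. A totally disconnected group need not have such a series, and the following case of Mellick's question remains open.

\begin{question}\label{tdlc}
Let $G$ be a nondiscrete totally disconnected lcsc group with Property (T) and no nontrivial compact normal subgroup. The proof of Theorem \ref{fundamental} shows that the fundamental group of $\Rel(G,\lambda)$ contains $\Mod(G)$. Are the two groups equal?
\end{question}

\end{document}
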